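# Formal groups and the displacement problem for toric fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukaya, Oh, Ohta and Ono asked whether every non-displaceable Lagrangian fiber of a compact toric manifold is bulk-balanced. We show that the answer is yes in real dimension four and no in every higher dimension. The counterexamples come from a new obstruction to displacement: a fiber is non-displaceable if its critical point equation can be solved in a formal group over a local field. The obstruction detects tori whose Floer cohomology vanishes even over the integral Novikov ring, and each height of formal groups detects fibers that the lower heights miss.

## 1. Introduction

Let X be a closed symplectic toric manifold of dimension 2n, with Delzant polytope
$$P=\{u\in\mathbb R^n:\ \ell_i(u)\ge0,\ i=1,\dots,m\}$$
and primitive inward normals $v_i=d\ell_i$. For $u\in\operatorname{Int}P$ let L(u) be the Lagrangian torus over u. We normalize so that the basic disc $\beta_i$ has area $\ell_i(u)$. Write $\ell=(\ell_1,\dots,\ell_m)$ and $h=\min_i\ell_i$. The problem is to decide which L(u) can be displaced by a Hamiltonian diffeomorphism.

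### Previous results

Fukaya, Oh, Ohta and Ono call L(u) *bulk-balanced* if it is, in a precise sense, a limit of fibers with nonzero bulk-deformed Floer cohomology [FOOO, Definition 3.17]. They prove that such fibers are non-displaceable and ask for the converse [FOOO, Proposition 3.19, Problem 3.20].

Kim and Lee [KL, Theorems A, B] proved that a bulk-balanced fiber has the following property:

> (∗) For every nonzero $\xi\in\mathbb Z^n$, the minimum of the numbers $\ell_i(u)$ with $\langle\xi,v_i\rangle\neq0$ is attained at least twice.

Quasimap Floer theory detects no further fibers in closed smooth toric manifolds [ABM].

In the other direction, McDuff [Mc] displaces fibers by *probes*. A probe is a rational segment that enters P through the interior of a facet, integrally transversely to it. Fibers less than halfway along a probe are displaceable.

Abreu, Borman and McDuff [ABM] extended this method and settled the case of Hirzebruch surfaces. They state the expectation that all fibers with vanishing invariants are displaceable, and leave it open even in dimension four. In that dimension Schmitz [Sc, Theorems B, C] displaces almost all fibers of certain almost toric fibrations. He also shows that L(u) has displacement energy h(u) if u has a unique closest edge and $h(u)<\frac12\max h$.

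### New results

Let O be a complete discrete valuation ring with finite residue field and maximal ideal $\mathfrak m$. Let val be any positive real multiple of its valuation. Let Γ be a one-dimensional commutative formal group law over O which is additive or has reduction of finite height. It makes $\mathfrak m$ into an abelian group $\Gamma(\mathfrak m)$.

Call $a\in\mathbb R^m_{>0}$ **formally balanced** if, for some such (O, val, Γ), there are $z_1,\dots,z_m\in\mathfrak m$ with
$$\operatorname{val}z_i=a_i,\qquad \sum_i z_i\otimes v_i=0\ \text{ in }\ \Gamma(\mathfrak m)\otimes\mathbb Z^n. \tag{1}$$
For the additive law, (1) is the critical point equation of the leading order potential with free coefficients. There are two new freedoms: a prime number may have any positive valuation, and addition may be replaced by Γ.

**Theorem A.** *If ℓ(u) is a limit of formally balanced vectors, then L(u) is non-displaceable.*

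For n ≥ 3 and A, B > 0, let $X_n(A,B)$ be the Fano manifold $\mathbb P(\mathcal O\oplus\mathcal O(2))\to\mathbb{CP}^{n-1}$ with facet functions
$$\ell_i=u_i\ (1\le i<n),\qquad \ell_n=A+2u_n-\sum_{i<n}u_i,\qquad \ell_0=u_n,\qquad \ell_\infty=B-u_n .$$

**Theorem B.** *A fiber of $X_n(A,B)$ is non-displaceable if and only if $\ell_1=\dots=\ell_n$ and either $\ell_0=\ell_\infty$ or $\ell_1\le\min(\ell_0,\ell_\infty)$. If $(n-2)B>2A$, the fibers with*
$$\frac{A}{n-2}<\ell_1=\dots=\ell_n<\frac{A+2B}{n+2}$$
*form a continuum of non-displaceable fibers, none of which is bulk-balanced.*

Theorem B uses only the additive law, with residue characteristic 2. The next result shows that the expectation of [FOOO, ABM] cannot be rescued by changing the coefficients of Floer cohomology. Let Λ be the completion of the group ring $\mathbb Z[H_2(X,L;\mathbb Z)]$ with respect to area.

**Theorem C.**

1. *There is a toric Fano manifold of real dimension 20 with a non-displaceable fiber L which is not bulk-balanced and whose Floer cohomology vanishes over Λ and over every commutative Λ-algebra.*
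2. *For every ν ≥ 1 there is a fiber of a toric Fano manifold which Theorem A detects using a formal group of height ν, but not using additive laws or laws of smaller height.*

Part 1 covers all characteristics, all rank one local systems and all B-fields.

**Theorem D.** *A fiber of a closed toric four-manifold is non-displaceable if and only if it is bulk-balanced. A displaceable fiber with $h(u)<\max h$ has displacement energy h(u).*

These fibers are listed explicitly in §5.2. Theorems B and D together settle [FOOO, Problem 3.20] in every dimension; the case of $S^2$ is elementary. I do not know whether the converse of Theorem A holds in general.

**Sources of the methods.** Theorem A is proved without holomorphic curves. We use Givental's homogeneous generating functions [Gi], as developed in [Th, Al], and an index modeled on that of Fadell and Husseini [FH]. Lemma 5 uses a device from Agrachev's theory of systems of quadrics [Ag]. The final partition of unity argument follows Entov and Polterovich [EP]. Characteristic 2 appears in toric Floer theory in [AA], and related effects of integer coefficients for negative line bundles appear in [AK]. The first step of Proposition 7 is Schmitz's straightening of a polygon by nodal slides [Sc], which builds on [MS].

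## 2. A real-valued equivariant index

Let K be the kernel of the map $T^m\to T^n$, $e_i\mapsto v_i$. It is a torus, and it acts on $V=\mathbb C^m$ with characters $\chi_1,\dots,\chi_m$. These generate the character lattice $K^\vee$, subject exactly to the relations $\sum\langle\xi,v_i\rangle\chi_i=0$. So a solution of (1) is a homomorphism $z:K^\vee\to\Gamma(\mathfrak m)$ with $z(\chi_i)=z_i$.

Fix such a solution and put $|a|=\sum a_i$.

**Proposition 1.** *There is a 2-periodic cohomology theory $\mathcal H$ on K-spaces with $\mathcal H^0(\mathrm{pt})=O$ and the following properties.*

* *The kernel I(S) of $O\to\mathcal H^0(S)$ is an ideal, and $I(S)I(S')\subset I(S\cup S')$ for invariant open sets S, S′.*
* *For $W=\bigoplus\chi_i^{\oplus d_i}$ we have $I(W\setminus0)=(\prod z_i^{d_i})$ and $\mathcal H^1(W\setminus0)=0$.*

*Proof.* Let k be the residue field of O and $\mathbb W(k)$ its ring of Witt vectors. If Γ is additive, let E be 2-periodic ordinary cohomology with coefficients $\mathbb W(k)$. Otherwise let E be the Morava E-theory of the reduction of Γ. In both cases E is an even periodic $E_\infty$ ring spectrum ([GH] in the second case), and $E_0$ is a power series ring over $\mathbb W(k)$ in finitely many variables.

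There is a continuous homomorphism $E_0\to O$, inducing the identity on k, that carries the formal group law of E to one isomorphic to Γ. In the second case this is the Lubin–Tate theorem [LT]. Isomorphisms of formal group laws preserve valuations of points, so we may assume that the two laws are equal.

Let an extra circle act trivially on all spaces, and let R be the $E_\infty$ ring of E-cochains on $B(S^1\times K)$. It is even periodic, with $R_0=E_0[[t_0,\dots,t_r]]$. Here $t_0$ comes from the extra circle, and $t_1,\dots,t_r$ are the Euler classes of a basis of $K^\vee$.

Send $t_0$ to a uniformizer of O and the other $t_j$ to the values of z on this basis. This defines a surjection $R_0\to O$ which takes the Euler class of $\chi_i$ to $z_i$. Both rings are regular local, so the kernel is generated by a regular sequence $y_1,\dots,y_s$. Hence
$$Q=R/y_1\wedge_R\dots\wedge_RR/y_s$$
has homotopy O in even degrees and 0 in odd degrees. The quotient of an even $E_\infty$ ring by a non-zero-divisor admits a unital R-bilinear product [EKMM, Theorem V.4.1]. Therefore Q admits one too. We do not need associativity.

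Let C(S,S′) be the R-module of E-cochains on the Borel construction of the pair (S,S′) for the group $S^1\times K$. Set
$$\mathcal H^q(S,S')=\pi_{-q}\big(Q\wedge_RC(S,S')\big).$$
This is a cohomology theory with values in $R_0$-modules, so I(S) is an ideal. It has relative cup products. Put $Y=S\cup S'$. Elements of I(S) and I(S′) lift to $\mathcal H^0(Y,S)$ and $\mathcal H^0(Y,S')$, so their product lifts to $\mathcal H^0(Y,Y)=0$.

By the Thom isomorphism, $C(W,W\setminus0)\to R$ is equivalent to multiplication by the Euler class on R. After smashing with Q it induces multiplication by $\prod z_i^{d_i}\ne0$ on O. The long exact sequence gives the last assertion. ∎

Define $\operatorname{ind}S=\inf\operatorname{val}I(S)$. Then:

* **(I1)** If there is a K-map S → S′, then ind S ≤ ind S′.
* **(I2)** For open S, S′ we have ind(S ∪ S′) ≤ ind S + ind S′.
* **(I3)** If moreover $\mathcal H^1(S\cap S')=0$, then ind(S ∪ S′) = max(ind S, ind S′), by Mayer–Vietoris.
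* **(I4)** $\operatorname{ind}(W\setminus0)=\sum d_ia_i$.

For a continuous invariant function g on W with g(0) = 0, put $\operatorname{ind}g=\operatorname{ind}\{g>0\}$. It is finite and monotone in g. By (I1) and (I2),
$$\operatorname{ind}(g\oplus g')\le\operatorname{ind}g+\operatorname{ind}g'. \tag{2}$$
If $W=W'\oplus V^d$, then
$$\operatorname{ind}g|_{W'}\le\operatorname{ind}g\le\operatorname{ind}g|_{W'}+d|a|. \tag{3}$$
For the second inequality, cover {g > 0} by the set of points (w′,w″) with g(w′,0) > 0 and the set with w″ ≠ 0.

## 3. Proof of Theorem A

### 3.1 The discrete action

Give V its real inner product and put $p_j(x)=\pi|x_j|^2$. The Hamiltonian vector field of H is $i\nabla H$.

Call a function on V *conical* if it is K-invariant, positively homogeneous of degree 2, and smooth away from 0. Its gradient is then Lipschitz. Call it *small* if the Lipschitz constant is at most 1. A small f defines a homeomorphism $\sigma_f$ of V by
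$$\sigma_f\big(w-\tfrac i2\nabla f(w)\big)=w+\tfrac i2\nabla f(w).$$

Conversely, let σ be a symplectomorphism of $V\setminus0$ which commutes with K and with dilations and is sufficiently $C^1$-close to the identity. Then $\sigma=\sigma_f$ for a small f. Indeed, as a function of $w=(x+\sigma x)/2$, the vector $-i(\sigma x-x)$ is homogeneous of degree 1 and has symmetric derivative. It is therefore the gradient of $f(w)=\frac12\langle w,-i(\sigma x-x)\rangle$.

Let N be odd and let $f=(f_1,\dots,f_N)$ be a tuple of conical functions. For $x=(x^1,\dots,x^N)\in V^N$, with cyclic indices, put $w^k=(x^k+x^{k+1})/2$ and
$$\mathcal A_f(x)=\sum_k f_k(w^k)-\frac12\sum_k\langle ix^k,x^{k+1}\rangle,\qquad \mu(f)=\operatorname{ind}\mathcal A_f-\frac{N-1}2|a| .$$
The gradient of $\mathcal A_f$ in $x^k$ is $\frac12(D_k+D_{k-1})$, where $D_k=\nabla f_k(w^k)+i(x^{k+1}-x^k)$. Since N is odd, x is critical exactly when all $D_k$ vanish. For small $f_k$ this means $x^{k+1}=\sigma_{f_k}(x^k)$ for all k.

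**Lemma 2.** *Let $f^s$, $s\in[0,1]$, be a linear path of tuples. Suppose that, for each s, the function $\partial_s\mathcal A_{f^s}$ vanishes near every nonzero critical point of $\mathcal A_{f^s}$. Then $\mu(f^s)$ is constant.*

*Proof.* Extend the vector field $-(\partial_s\mathcal A)\nabla\mathcal A/|\nabla\mathcal A|^2$ by zero at the critical points. On $V^N\setminus0$ it is locally Lipschitz, equivariant and homogeneous of degree 1, hence complete. Its flow identifies the sets $\{\mathcal A_{f^s}>0\}$. ∎

**Lemma 3.** *Let $f_k=\sum_jc_{kj}p_j$ and $\Theta_j=\frac1\pi\sum_k\arctan(\pi c_{kj})$. If no $\Theta_j$ is an integer, then $\mathcal A_f$ is a nondegenerate Hermitian form and $\mu(f)=\sum_j\lceil\Theta_j\rceil a_j$.*

*Proof.* The form splits over the coordinates of V, so fix one coordinate and drop j. The equation $D_k=0$ says that $x^{k+1}$ is obtained from $x^k$ by rotation through $2\arctan(\pi c_k)$. Thus the form is degenerate exactly when Θ is an integer.

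The set of tuples with Θ between two consecutive integers is convex in the variables $\arctan(\pi c_k)$, and it contains a constant tuple if it is nonempty. For a constant tuple the Fourier modes $x^k=e^{2\pi irk/N}$, $|r|\le(N-1)/2$, diagonalize the form. Its values on them are
$$N\cos^2(\pi r/N)\big(\tan(\pi\Theta/N)-\tan(\pi r/N)\big).$$
So the positive index is $(N-1)/2+\lceil\Theta\rceil$.

The set $\{\mathcal A_f>0\}$ equivariantly deformation retracts onto the positive eigenspace minus 0. Apply (I4). ∎

The same retraction works in families, and vector bundles over a convex set are trivial. So for a family $q_\theta$ of such nondegenerate forms over a convex set, $\{(\theta,x):q_\theta(x)>0\}$ is K-homotopy equivalent to a single $W\setminus0$.

For a conical H let $H_N=(H/N,\dots,H/N)$, with N entries, and define
$$\zeta(H)=\limsup_{N\text{ odd},\ N\to\infty}\mu(H_N).$$

### 3.2 Three estimates

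**Lemma 4.** *Let φ be the time-one map of a time-dependent conical Hamiltonian, and suppose that it displaces an open cone $U\subset V\setminus0$. There is a constant $C_\varphi$ such that $\zeta(H)\le C_\varphi$ for every conical H whose support in $V\setminus 0$ lies in U.*

*Proof.* By subdividing the isotopy, write $\varphi=\sigma_{g_d}\cdots\sigma_{g_1}$ with the $g_k$ small and d even. Take N so large that H/N is small, and consider the tuples $(g_1,\dots,g_d,sH_N)$.

A nonzero critical point satisfies $x^{d+1}=\varphi(x^1)$ and $x^1=\sigma_{sH/N}^N(x^{d+1})$. The map $\sigma_{sH/N}$ is the identity outside U, so it preserves U. If $x^{d+1}$ were in U, then $x^1$ and $\varphi(x^1)$ would both be in U, which is impossible. Hence
$$x^{d+1}=\dots=x^{d+N}=x^1\notin U,$$
and $\partial_s\mathcal A$ vanishes near this critical point. By Lemma 2, $\operatorname{ind}\mathcal A_{(g,H_N)}=\operatorname{ind}\mathcal A_{(g,0_N)}$.

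For any N-tuple f, the restriction of $\mathcal A_{(g,f)}$ to $\{x^1=\dots=x^{d+1}=0\}$ is the restriction of $\mathcal A_f$ to $\{x^1=0\}$. By (3), the indices of $\mathcal A_{(g,f)}$ and $\mathcal A_f$ differ by at most $(d+1)|a|$. Also $\mu(0_N)\le|a|$, by monotonicity and Lemma 3. So $C_\varphi=(2d+3)|a|$ works. ∎

The next estimate is where the index singles out the torus $\{p=a\}$.

**Lemma 5.** *Let $y=p_i/a_i-p_j/a_j$. If H is conical and $H\le c\max(y,0)$ for some c > 0, then $\zeta(H)\le3|a|$.*

*Proof.* Write $y=\sum_ly_lp_l$, so that $\sum_ly_la_l=0$. For $\theta\in[0,1]^N$ and $\eta\in[\frac12,\frac32]^m$, let $q_{\theta,\eta}$ be the discrete action of the tuple
$$f_k=\frac1N\Big(c\,\theta_k\,y+\sum_l\eta_lp_l\Big).$$
Let $\bar\theta$ be the mean of the $\theta_k$. The angles in Lemma 3 are
$$\Theta_l=c\bar\theta y_l+\eta_l+o(1),$$
uniformly as N → ∞.

Put $\eta^0=(\frac12,\dots,\frac12)$ and $S=\{(\theta,x):q_{\theta,\eta^0}(x)>0\}$. We have $\mathcal A_{H_N}\le\max_\theta q_{\theta,\eta^0}$, and $q_{\theta,\eta^0}(x)$ is affine in θ. An invariant partition of unity therefore gives a K-map $x\mapsto(\theta(x),x)$ from $\{\mathcal A_{H_N}>0\}$ to S. So it suffices to bound ind S.

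Cover [0,1] by relatively open intervals $J_1,\dots,J_e$, with only consecutive intervals meeting, such that for each l:

* the function $s\mapsto csy_l$ varies by less than 1/4 on each $\bar J_b$;
* $csy_l+\frac12$ is never an integer on the closure of an overlap $J_b\cap J_{b+1}$.

This is possible because $csy_l+\frac12$ is an integer for only finitely many $s\in[0,1]$. Next choose $\eta^b\in[\frac12,\frac32]^m$ such that $csy_l+\eta^b_l$ is never an integer on $\bar J_b$. These choices do not depend on N, which we now take large.

Let $S_b$ be the part of S over the convex set $\{\bar\theta\in J_b\}$. Over this set $q_{\theta,\eta^0}\le q_{\theta,\eta^b}$, and the latter forms are nondegenerate. Hence, for any $s\in J_b$,
$$\operatorname{ind}S_b-\tfrac{N-1}2|a|\le\sum_l\lceil csy_l+\eta_l^b\rceil a_l\le cs\sum_ly_la_l+\tfrac52|a|=\tfrac52|a|.$$
Over an overlap the forms $q_{\theta,\eta^0}$ are themselves nondegenerate, so $\mathcal H^1(S_b\cap S_{b+1})=0$. Adding the $S_b$ one at a time, (I3) gives $\operatorname{ind}S=\max_b\operatorname{ind}S_b$. ∎

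**Lemma 6.** *Let e be odd, and let $H^1,\dots,H^e$ be $T^m$-invariant conical functions with sum $c\sum p_j$, where $c\notin\mathbb Z$. Then*
$$\lceil c\rceil|a|\le\sum_b\zeta(H^b)+e|a|.$$

*Proof.* Join the tuple $f=(H^1_N,\dots,H^e_N)$ linearly to the constant tuple with entries $c\sum p_j/(eN)$. Every tuple on this path has sum $c\sum p_j$. Its entries have the form H/N, with H in a fixed bounded subset of the span of the $H^b$.

For such an H we have $(\nabla H)_j=2\pi b_j^H(x)x_j$. The function $b^H_j=\partial H/\partial p_j$ is real, smooth away from 0, invariant under $T^m$ and dilations, and linear in H. So $\sigma_{H/N}$ rotates the coordinate $x_j$ through the angle
$$2\arctan\big(\pi b_j^H(w)/N\big)=2\pi b_j^H(x)/N+O(N^{-2}).$$
In particular it preserves each $T^m$-orbit.

The composition of the eN maps therefore rotates every coordinate through $2\pi c+O(1/N)$. For large N it has no nonzero fixed point anywhere along the path. Lemmas 2 and 3 give $\mu(f)=\lceil c\rceil|a|$.

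On the subspace $\{x^1=x^{N+1}=\dots=x^{(e-1)N+1}\}$, the function $\mathcal A_f$ is a restriction of $\bigoplus_b\mathcal A_{H^b_N}$. By (2) and (3), $\mu(f)\le\sum_b\mu(H_N^b)+\frac{e-1}2|a|$. ∎

### 3.3 Conclusion

In Delzant's construction X = Z/K, where $Z=p^{-1}(\ell(P))$. The preimage of L(u) in Z is the torus $T=\{p=\ell(u)\}$. Since P is compact, there is a relation $\sum c_iv_i=0$ with all $c_i>0$. Thus Z lies in an ellipsoid $\{\sum c_ip_i=\text{const}\}$.

Suppose a Hamiltonian isotopy displaces L(u). Pull its Hamiltonian back to Z, extend it K-invariantly to the ellipsoid, and then extend it homogeneously to V. The resulting conical flow preserves Z and covers the given isotopy.

Its time-one map φ sends T to a disjoint subset of the same ellipsoid. By compactness, φ displaces a $T^m$-invariant open cone U containing T. By hypothesis, U contains $\{p=a\}$ for some formally balanced a. We use the index associated with this a.

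The cone U and the cones $\{p_i/a_i>p_j/a_j\}$, i ≠ j, cover $V\setminus0$. Their number $e=1+m(m-1)$ is odd. A $T^m$-invariant partition of unity on the unit sphere gives a decomposition
$$\sum_l p_l=H^0+\sum_{i\ne j}H^{ij}$$
into conical functions supported in these cones. By compactness, $H^{ij}$ is bounded above by a multiple of $\max(p_i/a_i-p_j/a_j,0)$.

Multiply the decomposition by a positive non-integer c. Lemmas 4, 5 and 6 give
$$c|a|\le C_\varphi+4e|a|.$$
This is false for large c. Theorem A follows. ∎

## 4. The counterexamples

For $X_n(A,B)$, equation (1) reads
$$z_1=\dots=z_n,\qquad [2]_\Gamma(z_n)+_\Gamma z_0=z_\infty. \tag{4}$$

### Proof of Theorem B

*Non-displaceability.* Let $\ell_1=\dots=\ell_n$ at u. Suppose first that $\ell_1\le\min(\ell_0,\ell_\infty)$. Approximate $(\ell_1,\ell_0,\ell_\infty)$ by triples (α,β,γ)/d of positive integers with β ≠ γ and $e=\min(\beta,\gamma)-\alpha>0$.

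Take $O=\mathbb Z_2[\varpi]$ with $\varpi^e=2$ and $\operatorname{val}\varpi=1/d$, and take the additive law. Then
$$z_0=\varpi^\beta,\qquad z_\infty=\varpi^\gamma,\qquad z_1=\dots=z_n=(z_\infty-z_0)/2$$
solves (4), and $\operatorname{val}z_1=\alpha/d$.

If instead $\ell_0=\ell_\infty$, take the additive law over $\mathbb F_2[[t]]$, with $z_1=\dots=z_n=t^\alpha$ and $z_0=z_\infty=t^\beta$. In both cases Theorem A applies.

*Displaceability.* If $\ell_i<\ell_j$ for some $1\le i,j\le n$, use the probe from facet i along which $\ell_i$ increases and $\ell_j$ decreases at unit rate, with all other functions constant.

In the remaining case, one of $\ell_0,\ell_\infty$ has a value b strictly smaller than all the other facet functions. Take the line through u along which $\ell_0,\ell_1,\ell_2,-\ell_\infty$ increase at unit rate and the other functions are constant. Within lattice distance b of u it meets no other facet. So it contains a probe of length greater than 2b, with u at distance b from its start.

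*Failure of bulk-balancing.* The displayed interval in the theorem is the condition $\ell_1=\dots=\ell_n<\min(\ell_0,\ell_\infty)$. There (∗) fails for $\xi=e_n$, which pairs nontrivially only with $v_n,v_0,v_\infty$. ∎

### Proof of Theorem C

Fix ν ≥ 1, put $n=2^{\nu+1}+1$, and let $Y=X_n(1,n)$. It has a fiber with
$$\ell_1=\dots=\ell_n=1,\qquad\ell_0=2^\nu,\qquad\ell_\infty=2^\nu+1 .$$
Let X be the product of the manifolds (Y, cω) for $c=1,\dots,2^\nu$, and let L be the product of these fibers.

Over $\mathbb F_2[[t]]$ take the Honda formal group law of height ν, for which $[2](z)=z^{2^\nu}$. In the factor c, set $z_1=\dots=z_n=t^c$ and $z_\infty=t^{c(2^\nu+1)}$, and define $z_0$ by (4). Then $\operatorname{val}z_0=2^\nu c$. By Theorem A, L is non-displaceable.

*Part 2.* Suppose a vector very close to that of L is formally balanced by (O, val, Γ). By (4) there are elements $z^{(c)}$ with
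$$\operatorname{val}z^{(c)}\approx c,\qquad \operatorname{val}\,[2]z^{(c)}\approx2^\nu c\qquad(c=1,\dots,2^\nu).$$
If Γ is additive, or if the residue characteristic is odd, then $\operatorname{val}\,[2]z-\operatorname{val}z$ does not depend on z. This is a contradiction.

Suppose then that the residue characteristic is 2 and the height is g < ν. Write $[2](z)=\sum b_jz^j$, so that $b_{2^g}$ is a unit. The minimum of $\operatorname{val}b_j+j\operatorname{val}z$ is at most $2^g\operatorname{val}z$, and it is attained only at indices $j\le2^g$. It is attained at a single index for all but at most $2^g-1$ values of val z. So some c has $\operatorname{val}\,[2]z^{(c)}\le2^g\operatorname{val}z^{(c)}$, again a contradiction.

*Part 1.* Take ν = 1, so that X = (Y, ω) × (Y, 2ω) with $Y=X_5(1,5)$. Property (∗) fails as in Theorem B.

Since X is Fano, Floer cohomology is defined over the integers [FOOO-Z]. By [CO], all nonconstant holomorphic discs on L have Maslov index at least 2. Those of index 2 are the basic discs, and for the standard spin structure each basic class counts once through a given point. Write $Z_i\in\Lambda$ for the monomial of $\beta_i$. The Floer differential of $\xi\in H^1(L;\mathbb Z)$ is then $\pm\sum\langle\xi,v_i\rangle Z_i$ times the unit.

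Use primes for the second factor. The multiples of the unit by $D=2Z_5+Z_0-Z_\infty$ and by $D'=2Z'_5+Z'_0-Z'_\infty$ are exact. Hence so is its multiple by
$$Z_5'D-Z_5D'=Z_5'Z_0-Z_5'Z_\infty-Z_5Z_0'+Z_5Z_\infty' .$$
These four monomials have areas 4, 5, 5, 7, so this element is invertible in Λ. The unit is therefore exact, and it stays exact after any change of coefficient ring. So the Floer cohomology vanishes. ∎

## 5. Dimension four

From now on n = 2, and all lengths are lattice lengths.

### 5.1 The shrinking polygon

Let M = max h and $P(t)=\{h\ge t\}$. For an edge F of P put $F(t)=P(t)\cap\{\ell_F=t\}$. We say that F is *alive* while $|F(t)|>0$, and that it *dies* when this length reaches 0. "At time c−" means for all t < c sufficiently close to c.

In a Delzant polygon, an edge E with neighbors G, H has self-intersection $E^2$ defined by $v_G+v_H=-E^2v_E$. As t increases, E shrinks at speed $2+E^2$.

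Suppose E dies at time ε. Then $E^2\ge-1$, and the constant function $\ell_G+\ell_H+E^2\ell_E$ equals $(2+E^2)\varepsilon$. If $E^2\ge0$, this forces ε = M. The same conclusion holds if two adjacent (−1)-edges die together, because their outer neighbors have opposite normals. Thus, at each time ε < M, only pairwise disjoint (−1)-edges die, and for these
$$\ell_E=\ell_G+\ell_H-\varepsilon. \tag{5}$$
By induction, P(t) is Delzant for all t < M.

Let $P^t\supset P$ be the polygon defined by the inequalities $\ell_F\ge0$ for the edges alive at time t. By (5) and induction, it is Delzant with the same normals as P(t). The polygon $P^{\varepsilon-}$ is obtained from $P^\varepsilon$ by corner cuts of size ε, and each cut lowers the perimeter by ε. We use three facts.

**(W1)** An edge F has length $|F(t)|+(2+F^2)t$ in $P^t$. In particular its length in $P^{c-}$ is at least $(2+F^2)c$.

**(W2)** Every Delzant polygon has at least three edges with $F^2\ge-1$. Indeed, this holds for each edge whose normal is a vertex of the convex hull of the normals.

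**(W3)** If P(M) is a point, all edges have $F^2\ge-1$ at time M−, so the fan is that of a toric del Pezzo surface.

If P(M) is a segment, two edges $F^\pm$ with opposite normals converge to it. They are sections of a ruling. Each end of the segment is the limit of a fiber whose components have self-intersection at least −1. Such a fiber is one 0-edge (a *simple end*) or two (−1)-edges (a *double end*). At time M−, the sum $(F^+)^2+(F^-)^2$ is minus the number of double ends.

### 5.2 The non-displaceable fibers

We will show that L(u) is non-displaceable exactly in the following cases:

* **(a)** an edge dies at the point u at a time less than M;
* **(b)** P(M) = {u};
* **(c)** P(M) is a segment containing u, and u is its midpoint or the end nearer to u is double.

We first check that these fibers are bulk-balanced. By [FOOO, Theorem 4.5, Corollary 4.6] it suffices to solve the leading term equation in $(\mathbb C^*)^2$. By (5), an edge E that died before time h(u) has $\ell_E(u)>\max(\ell_G(u),\ell_H(u))$ with $v_G,v_H$ independent. Such edges do not enter that equation.

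In case (a), the leading polynomial is $y_1+y_2+y_1y_2$, which has the critical point (−1,−1).

In case (b), the exponents of the leading polynomial positively span the plane, so it has a minimum on $\mathbb R_{>0}^2$.

In case (c), at an interior point of the segment, the first polynomial is $y_2+y_2^{-1}$. We need $y_2=\pm1$ and a critical point in $y_1$ of the second polynomial. If u is nearer a double end, that polynomial is $y_1(1+y_2)$ in suitable coordinates, and we take $y_2=-1$. At the midpoint we take $y_2=1$, which gives $\alpha y_1+\beta y_1^{-1}$ with α, β > 0. A double endpoint is a limit of the points just treated, so it is bulk-balanced by definition.

It remains to displace all other fibers.

### 5.3 Extending a chord to a probe

We use the standard operations on almost toric fibrations [Sy, §6], [Ev, Chapter 8], [Sc, §2.3]. A *nodal trade* replaces a corner by a node. A *nodal slide* moves a node along an embedded segment of its eigenline containing no other node. Neither operation changes the symplectic manifold, and the fibers are unchanged outside an arbitrarily small neighborhood of the corner or segment. We regard the base as the fixed disc P, carrying the fixed function h, with a changing integral affine structure.

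McDuff's argument is local near a probe, so it applies to an embedded probe in such a base that misses the nodes. A fiber at distance b from the start of a probe of length greater than 2b has displacement energy at most b [Mc, Lemma 2.4], [Br, Proposition 3.4].

A **chord of level c** is a line γ(s) in the plane, with primitive integral velocity, such that:

* h∘γ has maximum c > 0, attained on an interval $[s_-,s_+]$, possibly a point;
* h∘γ has slope 1 just before $s_-$ and slope −1 just after $s_+$;
* at time c−, the line enters P(t) through the interior of an edge.

At time c− the chord divides ∂P(t) into two arcs, whose lengths are affine functions of t. Call the chord **admissible** if both affine functions are positive at t = 0. Their values at 0 add up to the perimeter of $P^{c-}$.

**Proposition 7.** *Let γ be an admissible chord and $u=\gamma(s_0)\in\operatorname{Int}P$. Assume one of the following:*

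* *(α) $s_-\le s_0<(s_-+s_+)/2$;*
* *(β) $s_0<s_-$, and one fixed edge is the unique closest edge to γ(s) for all $s\in[s_0,s_-)$.*

*Then L(u) is displaceable. If $s_0\le s_-$, its displacement energy is at most h(u).*

*Proof.* Fix t < t′ < c close to c, with t > h(u) in case (β).

*Step 1: straighten the level sets.* Perform a nodal trade at each corner. Slide the nodes along the trajectories of the vertices of the shrinking polygon, up to level t′.

Near such a trajectory, h = min(x,y) in suitable integral affine coordinates. Behind the node, min(x,y) and x − y are coordinates for the new affine structure. So h becomes affine there.

Where an edge dies, (5) gives coordinates with $h-\varepsilon=\min(x,y,x+y)$. Two nodes arrive along the negative coordinate axes. Slide the one on the x-axis slightly past the origin and leave it there. It lies at level ε, and its eigenline is tangent to that level.

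Now $x'=x+\min(0,y)$ and y are affine coordinates near the origin, and $h-\varepsilon=\min(x',y)$. The second node is approaching along the diagonal x′ = y, so we are back in the previous model. It continues through the origin and along the trajectory of the new vertex.

After this step h is integral affine on {h < t′} away from the nodes, and its level sets there are closed straight lines. For each edge that died at a time ε < c there is one node at level ε, with eigenline along that level.

These operations miss u and the incoming part of γ above level t. In case (β) they miss all of $\gamma([s_0,s_-])$. The outgoing part of γ above level t either misses them too, or follows the trajectory of a vertex. In the latter case it runs along the eigenline of a node at level t′.

*Step 2: distribute the nodes.* Continue both ends of γ downward from level t as straight lines. Along each of the two strands, h decreases at unit speed. We must keep the strands apart.

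They divide each level circle into two arcs. Between node levels, the lengths of these arcs are affine functions of h. Let $A_1,A_2$ be the values of the current affine functions at h = 0. Initially both are positive, by admissibility.

By the local model of a node, passing downward across a node at level ε changes the length function of the arc containing it by −(ε − h). So the corresponding $A_j$ drops by ε.

Treat the nodes one at a time, in order of decreasing level. Just before a node of level ε is treated, $A_1+A_2$ is the perimeter of a Delzant polygon that admits a corner cut of size ε. Both edges at that corner are longer than ε. Hence
$$A_1+A_2>2\varepsilon .$$
Assign the node to an arc with $A_j>\varepsilon$. Then both values stay positive.

To realize the assignments at a given level, slide the nodes around the level circle without crossing the incoming strand. The circle minus that strand is an interval. Any prescribed number of nodes can be placed on either side of the outgoing strand without changing their order.

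If a node lies on the incoming strand, first push it off. By Step 1 this can happen only below u. None of these slides touches u or the part of the line already constructed. In case (β) they also leave the segment $\gamma([s_0,s_-])$ unchanged.

Each current length function is positive at the current level and at 0, hence at all levels in between. So the strands remain disjoint all the way to the boundary.

*Step 3: displace.* We have an embedded straight segment of length $2c+s_+-s_-$, integrally transverse to the boundary. The point u is at distance $c+s_0-s_-$ from its start, which is less than half its length. This distance equals h(u) when $s_0\le s_-$.

If the outgoing strand contains the node at level t′, slide that node down the strand almost to the boundary, and end the probe just before it. The probe displaces L(u), with the stated energy bound. ∎

**Lemma 8.** *The following lines are admissible chords. In (T) and (C), F and G are adjacent edges at time c−, the level is c, and the line enters through F.*

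* **(T)** *The line $\{\ell_G=c\}$, provided F is not a (−1)-edge dying at time c.*
* **(C)** *The line $\{\ell_F+\ell_G=2c\}$, provided that at time c− we have $|F(t)|>2(c-t)$ and $|G(t)|\ge2(c-t)$, and some edge has nonnegative self-intersection.*
* **(S)** *If P(M) is a segment, any line that crosses its interior integrally transversely.*

*Proof.* (T) At time c−, every edge has length at least c − t, with equality only for a (−1)-edge dying at time c. So the line meets both neighbors of G(t), at distance c − t from G(t), and it meets F(t) in its interior. It is therefore a chord.

One arc has length $|G(t)|+2(c-t)$. The value of the other at t = 0 is the total length of the edges of $P^{c-}$ other than G, minus 2c. By (W1) and (W2), two of these edges have length at least c. Either there is a further edge, or the polygon is a triangle with sides at least 3c. So this value is positive.

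(C) The length conditions make the line a chord, and one arc has length 4(c − t). By (W1) and (W2), three edges of $P^{c-}$ have lengths at least 2c, c and c. As before, the perimeter is strictly greater than 4c.

(S) Let d be the distance from the crossing point to an end of the segment. The arc around that end has length 2d + 4(M − t) if the end is simple, and 2d + 3(M − t) if it is double. This does not depend on the slope of the line, because changes along $F^+$ and $F^-$ cancel. ∎

### 5.4 Proof of Theorem D

Let u be a point not listed in §5.2, and put a = h(u). We find a chord to which Proposition 7 applies.

**Case 1: a = M.** Then P(M) is a segment and u is strictly nearer to a simple end. Apply (T) with c = M and $G=F^+$, taking F to be the 0-edge at that end. Condition (α) holds.

**Case 2: a < M and u is a vertex of P(a).** No edge dies at u, so the two edges at u are adjacent at time a− and alive at time a. Apply (T) with c = a. Condition (α) holds, with $s_0=s_-$.

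**Case 3: a < M and u is interior to an edge F(a).** Choose integral affine coordinates (x,y) with $y=\ell_F$. Write
$$F(t)=[\lambda(t),\rho(t)]\times\{t\}\qquad(a\le t\le\tau),$$
where τ is the time at which F dies, or M if it does not die. The function λ is convex and ρ is concave, and both have integer slopes. Primes will denote left derivatives. At time c− we have
$$\lambda'(c)-\rho'(c)=2+F^2 .$$
In the interior of the region swept out by the F(t), the unique closest edge is F.

For each integer k, follow the ray $r_k$ from u in direction (k,1) until it first meets the boundary of this region. Whenever its line is one of the chords below, condition (β) holds.

Suppose $r_k$ hits the left side at level c, and let G be the left neighbor of F at time c−. Then $\lambda'(c)\ge k+1$, and $\ell_G$ changes along $r_k$ at rate $k+1-\lambda'(c)$. So:

* if $\lambda'(c)=k+1$, the line is $\{\ell_G=c\}$;
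* if $\lambda'(c)=k+2$, the line is $\{\ell_F+\ell_G=2c\}$.

In the first situation (T) applies. Indeed, if F died at time c, the ray would also hit the right side there. This would give $\rho'(c)\le k-1$, hence $F^2\ge0$. The same statements hold with left and right exchanged.

If some ray hits the interior of a top segment, then (S) applies. Otherwise there is a k such that $r_k$ hits the left side at a level $c_L$ and $r_{k+1}$ hits the right side at a level $c_R$. Here the sides include their top endpoints. If (T) applies to neither ray, then
$$\lambda'(c_L)\ge k+2,\qquad\rho'(c_R)\le k-1. \tag{6}$$
By convexity $F^2\ge1$ at time τ−, so τ = M. Two subcases remain.

*(i) At time M−, $F^2=1$ and both neighbors of F have nonnegative self-intersection.*

Then $\lambda'=k+2$ on $[c_L,M]$ and $\rho'=k-1$ on $[c_R,M]$. By symmetry assume $c=c_L\ge c_R$. At time c− we have $F^2=1$, so $|F(t)|\ge3(c-t)$.

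The left neighbor G remains the left neighbor until time M. So either G is alive at time c, or c = M and $G^2\ge0$. In both cases $|G(t)|\ge2(c-t)$ at time c−. Thus (C) applies to $r_k$.

*(ii) Otherwise.*

The only toric del Pezzo surfaces with an edge of positive self-intersection are $\mathbb{CP}^2$ and its one-point blow-up, and these fall under (i). So P(M) is a segment, of length δ say, and we may take $F=F^+$.

At level M the two lines are a distance M − a apart. By (6),
$$\delta+2(M-c_L)+2(M-c_R)\le M-a.$$
In particular $\delta<\min(c_L,c_R)\le M$.

The length of $F^-$ in $P^{M-}$ is $\delta+(2+(F^-)^2)M$. It is positive, so $(F^-)^2\ge-2$. By (W3), and since we are not in (i), we have $(F^-)^2=-2$ and one of the following:

* $F^2=1$ and exactly one end is simple;
* $F^2=2$ and both ends are simple.

In the first situation both equalities $\lambda'(M)=k+2$ and $\rho'(M)=k-1$ hold. In the second, one of them holds. So by symmetry we may assume that the left end is simple, with 0-edge G, and that $\lambda'=k+2$ on $[c,M]$, where $c=c_L$.

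During the times [c,M), no edge dies between F and G, because λ′ is constant. No edge dies between G and $F^-$ either: the edge $F^-$ has length at most δ < c in every $P^t$, so it admits no corner cut of size at least c.

Hence $G^2=0$ already at time c−, and $|G(t)|=2(M-t)\ge2(c-t)$. The edge F does not die. So (C) applies to $r_k$.

We have displaced every fiber not listed in §5.2. The listed fibers are bulk-balanced, hence non-displaceable. In Cases 2 and 3, Proposition 7 bounds the displacement energy above by h(u). The lower bound h(u) holds for all toric fibers [Br, Proposition 3.2]. This proves Theorem D. ∎
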